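\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\F{\mathcal{F}}
\def\C{\mathcal{C}}

\begin{document}

\title{A sharp boundary between jumps and non-jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A number $\alpha\in[0,1)$ is a \emph{jump} for $3$-graphs if, for some $c>0$, every fixed density above $\alpha$ forces arbitrarily large subgraphs of density at least $\alpha+c$. Baber and Talbot found the only two intervals of jumps known beyond $2/9$. The longer one is $[\pi(K_4^-),8/27)$, where $\pi(K_4^-)$ is the Tur\'an density of $K_4^-=\{123,124,134\}$.

We show that this interval is immediately preceded by an interval of non-jumps. That is, there is $\delta>0$ such that $\alpha\in[\pi(K_4^-)-\delta,8/27)$ is a jump if and only if $\alpha\ge\pi(K_4^-)$. The proof does not need the value of $\pi(K_4^-)$, which remains unknown.

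More generally, the extremal density of any class of $3$-graphs that contains an edge and is closed under subgraphs and substitution is the right endpoint of an interval of Tur\'an densities. The length of this interval does not depend on the class.
\end{abstract}

\section{Introduction}

An \emph{$r$-graph} $G$ consists of a vertex set $V(G)$ and a family $E(G)$ of $r$-element subsets of it. If $G$ has $n$ vertices, its \emph{density} is $|E(G)|/\binom nr$. A number $\alpha\in[0,1)$ is a \emph{jump} for $r$ if some $c>0$ has the following property: given $\epsilon>0$ and $t\ge r$, every sufficiently large $r$-graph of density at least $\alpha+\epsilon$ has a $t$-vertex subgraph of density at least $\alpha+c$.

All numbers in $[0,r!/r^r)$ are jumps, by a theorem of Erd\H os \cite{E}, who conjectured the same for all of $[0,1)$. The first non-jumps are due to Frankl and R\"odl \cite{FR}. Gu \cite{Gu} recently showed that $r!/r^r$ itself is a non-jump when $r\ge5$ (see also \cite{GS}).

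For $r=3$, later non-jumps include $5/9$ \cite{FPRT} and $4/9$ \cite{LM}. Liu and Pikhurko \cite{LP} found a whole interval of non-jumps ending at $1$, and Li and Liu \cite{LL} lowered its left end to $5/16$. In the other direction, Baber and Talbot \cite{BT} used flag algebras to show that $[0.2299,0.2315]$ and $[0.2871,8/27)$ consist of jumps. These results do not locate any point at which an interval of one kind meets an interval of the other. We identify such a point.

From now on $r=3$. The \emph{Tur\'an density} $\pi(\F)$ of a family $\F$ is the limit, as $n\to\infty$, of the largest density of an $n$-vertex $3$-graph containing no member of $\F$. For $K_4^-=\{123,124,134\}$ we have $2/7\le\pi(K_4^-)\le0.2871$, by \cite{FF} and \cite{BT}.

\begin{theorem}\label{main:thm}
There is $\delta>0$ such that a number $\alpha\in[\pi(K_4^-)-\delta,\,8/27)$ is a jump for $r=3$ if and only if $\alpha\ge\pi(K_4^-)$.
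\end{theorem}

The proof is phrased in terms of Lagrangians. For nonnegative weights $x=(x_v)_{v\in V(G)}$ put
\[
\lambda(G,x)=6\sum_{uvw\in E(G)}x_ux_vx_w,
\]
and write $x(W)=\sum_{v\in W}x_v$. We call $x$ a \emph{weighting} if $x(V(G))=1$. The \emph{Lagrangian} $\lambda(G)$ is the maximum of $\lambda(G,x)$ over all weightings.

\begin{theorem}[Frankl and R\"odl \cite{FR}]\label{FR:thm}
A number $\alpha$ is a jump if and only if some finite family $\F$ satisfies $\pi(\F)\le\alpha<\min_{F\in\F}\lambda(F)$.
\end{theorem}

Let $\Pi$ be the closure of the set of Lagrangians of $3$-graphs. By results of Brown and Simonovits \cite{BS} and Pikhurko \cite{P}, this is also the set of Tur\'an densities of possibly infinite families. If $\alpha$ and $\F$ are as in Theorem \ref{FR:thm}, then no $G$ has $\alpha<\lambda(G)<\min_{F\in\F}\lambda(F)$, because the blow-ups of such a $G$ would be $\F$-free and too dense. Hence
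\begin{equation}\label{nonjump:eq}
\text{if $[a,b]\subseteq\Pi$, then no point of $[a,b)$ is a jump.}
\end{equation}

To \emph{substitute} $3$-graphs $H_v$, $v\in V(G)$, into $G$, take their disjoint union and add, for each $uvw\in E(G)$, all triples that meet each of $H_u,H_v,H_w$. A class $\C$ of $3$-graphs is \emph{closed} if it contains the single edge and is closed under taking subgraphs and under substitution. Put $\lambda(\C)=\sup_{G\in\C}\lambda(G)$.

\begin{theorem}\label{closed:thm}
There is an absolute constant $\delta>0$ such that $[\lambda(\C)-\delta,\lambda(\C)]\subseteq\Pi$ for every closed class $\C$.
\end{theorem}

Theorem \ref{main:thm} follows. In a substitution, a $4$-set with exactly two or three vertices in some $H_v$ spans at most two edges, so the class $\C$ of $K_4^-$-free $3$-graphs is closed. Blow-ups give $\lambda(\C)\le\pi(K_4^-)$, and uniform weightings give the reverse inequality. Thus Theorem \ref{closed:thm} and (\ref{nonjump:eq}) supply the non-jumps. The jumps come, as in \cite{BT}, from Theorem \ref{FR:thm} and $\lambda(K_4^-)=8/27$.

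Substitution never gives a Lagrangian smaller than those of its ingredients, so the intervals of \cite{LP,LL} are too high to be of use near $\pi(K_4^-)$. Most of our work goes into building a lower one.

\begin{lemma}\label{main:lem}
The set $\Pi\cap[2/9,1/4]$ contains an interval of positive length.
\end{lemma}

We store the digits of a real number in the successive stages of an infinite nested $3$-graph. Recursive constructions were used in this spirit by Pikhurko \cite{P} and by Liu and Pikhurko \cite{LP}. The difficulty is that a weighting may skip stages, and so give large weight to a remote digit. We prevent this by deleting a few very light edges. The vertices of these edges are kept in use by quadratic penalties, which come from complete bipartite links with varying sides. As I recall it, a penalty of this kind also underlies Gu's construction \cite{Gu}. Here we combine it with the ill-conditioned matrices of Alon and V\~u \cite{AV}. No computer calculation is needed beyond the bound quoted from \cite{BT}.

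\section{Building intervals via substitution}

\subsection{Basic facts}

If $x$ is a weighting, then the edges meeting a vertex set $W$ contribute at most $3x(W)$ to $\lambda(G,x)$. The result of substituting the $H_v$ into $G$ has Lagrangian
\begin{equation}\label{sub:eq}
\max_x\Big\{\lambda(G,x)+\sum_v\lambda(H_v)x_v^3\Big\},
\end{equation}
where $x$ runs over the weightings of $G$. We also use the identity
\begin{equation}\label{edge:eq}
24xyz=(x+y+z)^3-x^3-y^3-z^3-3\Delta(x,y,z),
\end{equation}
where $\Delta(x,y,z)=x(y-z)^2+y(z-x)^2+z(x-y)^2$.

Let $T_0$ be a single vertex, and obtain $T_{D+1}$ by substituting three copies of $T_D$ into an edge. By (\ref{edge:eq}) and induction, nonnegative weights $w$ of total $M$ satisfy
\begin{equation}\label{tree:eq}
\lambda(T_D,w)\le\frac14\Big(M^3-\sum_uw_u^3\Big),
\end{equation}
with equality when $w$ is constant. In particular $\lambda(\C)\ge1/4$ for every closed class $\C$.

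Let $C_0$ be a single vertex, and obtain $C_{n+1}$ by substituting $C_n$ and two single vertices into an edge. So $C_n$ has $2n+1$ vertices. Its Lagrangian $c_n$ satisfies $c_0=0$, $c_1=2/9$ and
\[
c_{n+1}=f(c_n),\qquad\text{where}\quad f(g)=\max_{0\le t\le1}\big\{\tfrac32t(1-t)^2+gt^3\big\}.
\]
The maximum is attained at some $t\ge1/3$, so $f(g')-f(g)\ge(g'-g)/27$ for $g'\ge g\ge0$. Therefore
\begin{equation}\label{step:eq}
c_{n+1}-c_n\ge6\cdot27^{-n-1}.
\end{equation}
Since $\frac32t(1-t)\le\frac6{25}(1+t+t^2)$ for all $t$, we have $f(6/25)\le6/25$. Thus $c_n$ increases strictly to a limit $c\le6/25<1/4$. By induction on $n$, deleting any vertex of $C_n$, $n\ge1$, leaves a $3$-graph of Lagrangian at most $c_{n-1}$.

\subsection{Proof of Theorem \ref{closed:thm}}

We assume Lemma \ref{main:lem}. Let $[a,a+\xi]\subseteq\Pi\cap[2/9,1/4]$ with $\xi>0$, and put $\delta=\xi^4/10^6$. Define
\[
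\Lambda(G,g)=\max_x\Big\{\lambda(G,x)+g\sum_vx_v^3\Big\}.
\]
This is continuous in $g$. By (\ref{sub:eq}), it lies in $\Pi$ whenever $g$ does. Let $b=\lambda(\C)\ge1/4$. As $\C$ is closed, (\ref{sub:eq}) also gives $\Lambda(G,b)\le b$ for all $G\in\C$.

Fix $\alpha\in[b-\delta,b)$, and note that $\alpha>a$. Among the $G\in\C$ with $\Lambda(G,a)\ge\alpha$ choose one with the fewest edges. Let $x$ attain $\Lambda(G,a)$ and put $q=\sum_vx_v^3$. Then
\[
\xi q\le(b-a)q\le\Lambda(G,b)-\Lambda(G,a)\le\delta .
\]
So $q\le(\xi/100)^3$, and every vertex has weight at most $\xi/100$. Moreover $\lambda(G,x)\ge\alpha-aq\ge1/5$.

Take a maximal family of disjoint edges of $G$, of size $k$ say. Its $3k$ vertices meet every edge, so $1/5\le9k\xi/100$, and hence $k>2/\xi$. By the AM--GM inequality these $k$ edges together contribute at most $2q$ to $\lambda(G,x)$. One of them, $e$, therefore contributes at most $\xi q$. With the minimality of $G$ this gives
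\[
\Lambda(G-e,a)<\alpha\le\Lambda(G-e,a+\xi).
\]
Hence $\alpha=\Lambda(G-e,g)$ for some $g\in[a,a+\xi]$, and so $\alpha\in\Pi$. Finally $b\in\Pi$ by definition. \qed

\subsection{A light vertex that cannot be dropped}

In $C_n$, deleting a vertex of small optimal weight $m$ costs only about $m^3$. We need a vertex whose deletion costs nearly $m^2$.

\begin{theorem}[Alon and V\~u \cite{AV}]\label{AV:thm}
The largest absolute value of an entry of the inverse of an invertible $n\times n$ matrix with entries in $\{0,1\}$ is $n^{(1/2+o(1))n}$.
\end{theorem}

\begin{lemma}\label{light:lem}
For every sufficiently large $L$ there are a $3$-graph $H$, a vertex $z$ of $H$ and a number $0<m\le L^{-L/2}$ with the following properties, where $h=c_{L+1}$ and $\theta=20000^{-L}m^2$.
\begin{itemize}
\item[(i)] We have $\lambda(H)=h$, and this is attained by a weighting with $x_z\le m$.
\item[(ii)] Every weighting with $x_z^2\le\theta$ satisfies $\lambda(H,x)\le h-\theta$.
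\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ be extremal in Theorem \ref{AV:thm} for $n=2L$, and let $J$ be the all-ones matrix. The matrix
\[
A=\begin{pmatrix}1&\mathbf 1^T\\ \mathbf 1&J-2B\end{pmatrix}
\]
has order $k=2L+1$ and entries $\pm1$. It is invertible, and $-\frac12B^{-1}$ is a block of $A^{-1}$. Let $1/m$ be the largest absolute value of an entry of $A^{-1}$. Then $m\le L^{-L/2}$ for large $L$.

Choose $\mathbf b\in\{-1,1\}^k$ to match the signs of a row of $A^{-1}$ containing such an entry. Then $\mathbf v=-A^{-1}\mathbf b$ has an entry of absolute value at least $1/m$. Changing the signs of some columns of $A$ does not alter $m$, so we may assume that $\mathbf v\ge0$.

Index the rows of $(A\mid\mathbf b)$ by $Y=V(C_L)$ and its columns by a new set $X$, the last column being $z$. Let $H$ have vertex set $X\cup Y$. Its edges are those of $C_L$, together with all triples formed by a row and two columns that have opposite signs in that row.

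Let $x$ be a weighting, let $t=x(Y)$, and let $\mathbf u$ be the restriction of $x$ to $X\setminus\{z\}$. Put $\mathbf I=A\mathbf u+x_z\mathbf b$. Row $y$ splits $X$ into two parts whose weights have sum $1-t$ and difference $I_y$. Hence
\begin{equation}\label{H:eq}
\lambda(H,x)=\lambda(C_L,x)+\tfrac32t(1-t)^2-\tfrac32\sum_{y\in Y}x_yI_y^2\le h-\tfrac32\sum_{y\in Y}x_yI_y^2 .
\end{equation}
Weights on $X$ proportional to $(\mathbf v,1)$ give $\mathbf I=0$ and $x_z\le m$. Choosing the weights on $Y$ optimally proves (i).

For (ii) put $\tau=27^{-L-1}$ and $\sigma=\tau m/(4k^2)$. Since $27^3<20000$, we have $\theta\le\tau\sigma^2$ for large $L$. In particular $x_z\le\sigma$.

The equality in (\ref{H:eq}) shows that $\lambda(H-y)\le f(c_{L-1})=c_L$ for each $y\in Y$, and clearly $\lambda(H-X)=c_L$. So if $x(X)\le\tau$, or $x_y\le\tau$ for some $y\in Y$, then by (\ref{step:eq})
\[
\lambda(H,x)\le c_L+3\tau\le h-3\tau\le h-\theta .
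\]
Otherwise, from $\mathbf u=A^{-1}(\mathbf I-x_z\mathbf b)$ we get
\[
\frac\tau2\le\|\mathbf u\|_1\le\frac{k^2}m\big(\|\mathbf I\|_\infty+\sigma\big).
\]
Thus $\|\mathbf I\|_\infty\ge\sigma$, and (\ref{H:eq}) gives $\lambda(H,x)\le h-\tau\sigma^2\le h-\theta$.
\end{proof}

\subsection{A single stage}

Let $P$ and $Q$ be disjoint copies of $T_D$. We call their vertices \emph{positions}. Distinguish three positions $p\in P$, $q\in Q$ and $o$, and number the others $1,\dots,K$, where $K=2\cdot3^D-3$. Given $L$ and $n\ge L$, put $g_p=g_q=g_o=c_{L+1}$ and $g_1=\dots=g_K=c_n$.

Consider nonnegative weights $w$ on the positions and a number $t\ge0$, which will be the weight of all later stages. Write $M=w(P)+w(Q)+t$, and define
\begin{gather*}
s(w,t)=6w(P)w(Q)t+\lambda(P,w)+\lambda(Q,w)+\sum_ug_uw_u^3,\\
\gamma=\sup_{t<M}\frac{s(w,t)}{M^3-t^3},\qquad \psi(w,t)=\gamma(M^3-t^3)-s(w,t).
\end{gather*}
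Thus $\psi\ge0$, and taking $w(P)=w(Q)=t$ shows that $\gamma\ge2/9$. For $M>0$, call $(w,t)$ \emph{thin} if $t\ge3M/4$. Call it \emph{full} if $t/M$ and all the numbers $3^Dw_u/M$ lie in $[1/4,1/2]$.

\begin{lemma}\label{stage:lem}
There are $D\ge7$ and $0<\epsilon\le3^{-D}/30$ such that the following hold for all sufficiently large $L$ and all $n\ge L$.
\begin{itemize}
\item[(i)] If $(w,t)$ is thin, then $\psi(w,t)\ge(M^3-t^3)/15$.
\item[(ii)] If $M>0$ and $\psi(w,t)\le\epsilon M^3$, then $(w,t)$ is thin or full.
\item[(iii)] Some full pair has $\psi(w,t)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By homogeneity we may take $M=1$. If $t\ge3/4$, then (\ref{tree:eq}) and $g_u\le1/4$ give
\[
s(w,t)\le\tfrac32t(1-t)^2+\tfrac14(1-t)^3\le0.3(1-t)\le0.15(1-t^3).
\]
As $2/9-0.15>1/15$, this proves (i). It also shows that $\gamma$ is attained, and only at pairs with $t<3/4$. So (iii) will follow from (ii).

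For (ii), first replace every $g_u$ by the limit $c$, and put $e=(1/4-c)9^{-D}>0$. Write $x=w(P)$ and $y=w(Q)$. By (\ref{tree:eq}), convexity and (\ref{edge:eq}),
\[
s(w,t)\le6xyt+(\tfrac14-e)(x^3+y^3)=\tfrac14(1-t^3)-\tfrac34\Delta(x,y,t)-e(x^3+y^3).
\]
Equality holds exactly when $w$ is constant on $P$ and constant on $Q$. Taking $x=y=t$ gives $\gamma\ge1/4-e/13$.

Now consider a zero of $\psi$ with $t\le3/4$. There $w$ is constant on $P$ and on $Q$, and
\[
\tfrac34\Delta(x,y,t)+e(x^3+y^3)\le e/13 .
\]
So $x,y\le1/2$ and $\Delta(x,y,t)\le9^{-D}$. The only zeros of $\Delta$ on the simplex are its centre and its corners, and the bounds on $x,y,t$ keep us away from the corners. We may therefore fix $D\ge7$ so large that these conditions force $x,y,t\in(1/4,1/2)$.

Every zero of $\psi$ with $t\le3/4$ then lies in the interior of the set of full pairs. By compactness there is $0<\epsilon\le3^{-D}/30$ such that $\psi\ge2\epsilon$ at all pairs that are neither thin nor full. As $L\to\infty$ the actual values $g_u$ tend to $c$, uniformly in $n\ge L$. Since $\gamma$ is always a maximum over $t\le3/4$, the actual $\psi$ converges uniformly to the one just considered. This proves (ii).
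\end{proof}

\subsection{Proof of Lemma \ref{main:lem}}

\paragraph{Parameters.}
Take $D$ and $\epsilon$ from Lemma \ref{stage:lem}, and put $\kappa=3^{-D}/4$. For large $L$ take $H,z,m,h,\theta$ from Lemma \ref{light:lem}, and set
\[
\ell=15L,\qquad\mu=2^{-\ell}m^2,\qquad\nu=3\cdot16^{\ell}m^2,\qquad\beta=c_{L+2}-c_{L+1}.
\]
Using $m\le L^{-L/2}$, (\ref{step:eq}) and $2^{15}>20000$, fix $L$ so large that
\begin{equation}\label{par:eq}
\beta+36\mu+\nu\le\epsilon,\qquad\beta\kappa^3>4\mu,\qquad\theta\kappa^3>36\mu .
\end{equation}
Then fix $n\ge L$ so large that $\eta=c_{n+1}-c_n$ satisfies $0<\eta\le\mu$.

\paragraph{The construction.}
For a sequence of digits $d=(d_1,d_2,\dots)$ from $\{0,\dots,K\}$ we define an infinite $3$-graph $G_d$. Its $i$th stage consists of two $3$-graphs $P_i$ and $Q_i$, obtained from $P$ and $Q$ by substituting
\begin{itemize}
\item a copy of $H$ at each of $p$ and $q$, in which the copies of $z$ are called $z_i$ and $z_i'$;
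\item $C_{L+2}$ at $o$ if $i=1$, and $C_{L+1}$ at $o$ if $i\ge2$;
\item $C_{n+1}$ at positions $1,\dots,d_i$, and $C_n$ at positions $d_i+1,\dots,K$.
\end{itemize}
For each $i$, add all triples with one vertex in $P_i$, one in $Q_i$ and one in a later stage. Then delete the triples $z_iz_i'v$ for which $v$ lies in a stage $j>i+\ell$.

Let $V(d)$ be the supremum of the Lagrangians of the finite subgraphs of $G_d$. Equivalently, it is the supremum of $\lambda(G_d,x)$ over weightings of possibly infinite support. Clearly $V(d)\in\Pi$ and $V(d)\ge2/9$. By (\ref{sub:eq}) and (\ref{edge:eq}), substituting $3$-graphs of Lagrangian at most $1/4$ into an edge gives another such $3$-graph. Hence $V(d)\le1/4$. It remains to show that the values $V(d)$ fill an interval.

Suppose that position $u$ of stage $i$ receives total weight $w_{i,u}$, where $\sum_{i,u}w_{i,u}=1$. Let $M_i$ be the total weight of stages $i,i+1,\dots$. We call stage $i$ thin or full if the pair $(w_i,M_{i+1})$ is, and we write $\psi_i=\psi(w_i,M_{i+1})$. To account for the deleted triples, define
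\[
\phi(a,a',t)=\min_{x,x'}\Big\{a^3\big(h-\lambda(H,x)\big)+a'^3\big(h-\lambda(H,x')\big)+6aa'x_zx'_z\,t\Big\},
\]
where $x,x'$ are weightings of $H$. Put $\phi_i=\phi(w_{i,p},w_{i,q},M_{i+\ell+1})$. Optimizing inside each substituted $3$-graph and telescoping, we obtain $V(d)=\sup_w\Phi_d(w)$, where
\begin{equation}\label{Phi:eq}
\Phi_d(w)=\gamma-\sum_i\psi_i-\sum_i\phi_i+\beta w_{1,o}^3+\eta\sum_i\sum_{u=1}^{d_i}w_{i,u}^3 .
\end{equation}

As a function of $t$, $\phi$ is nondecreasing and concave. By Lemma \ref{light:lem}(i) it lies between $0$ and $6m^2aa't$. So if $a+a'\le M$ and $t\le t'$, then
\begin{equation}\label{upper:eq}
\phi(a,a',0)=0,\qquad\phi(a,a',t')-\phi(a,a',t)\le2m^2M^2(t'-t).
\end{equation}
On the other hand, either $x_zx'_z>\theta$, or Lemma \ref{light:lem}(ii) applies to one of $x,x'$. Hence
\begin{equation}\label{lower:eq}
\phi(a,a',t)\ge\theta\min\{a,a',t\}^3 .
\end{equation}

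\paragraph{Long runs of stages cannot be skipped.}

\begin{lemma}\label{rigid:lem}
Let $R\ge1$ and suppose that $\Phi_d(w)\ge V(d)-64^{-R}\mu$.
\begin{itemize}
\item[(i)] Stage $1$ is full. Each of the first $R$ stages is thin or full, and no $\ell$ consecutive stages among them are all thin.
\item[(ii)] If $i+\ell\le R$, then there is $j>i$ such that $w_{j,u'}\ge w_{i,u}/16$ for all positions $u,u'$.
\end{itemize}
\end{lemma}

\begin{proof}
To \emph{reset $w$ at $i$} is to keep the first $i-1$ stages, and to redistribute the weight $M_i$ so that every stage from $i$ onwards is a scaled copy of the pair in Lemma \ref{stage:lem}(iii). We mark the new quantities with primes. For $j\ge i$ we have $\psi_j'=0$ and $M'_{j+1}\le M'_j/2$. So by (\ref{upper:eq})
\[
\sum_{j\ge i}\phi'_j\le\mu\sum_{j\ge i}(M'_j)^3\le2\mu M_i^3 .
\]
The last term of (\ref{Phi:eq}) falls by at most $\eta M_i^3\le\mu M_i^3$.

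Resetting at $1$ gives $w'_{1,o}\ge\kappa$. Since $\Phi_d(w')\le\Phi_d(w)+\mu$, it follows that
\[
\psi_1\le\beta(w_{1,o}^3-\kappa^3)+4\mu .
\]
By (\ref{par:eq}) this is at most $\epsilon$, and it is less than $\beta w_{1,o}^3$. A thin first stage would have $\psi_1\ge w_{1,o}/15\ge\beta w_{1,o}^3$. So stage $1$ is full.

Now let $2\le i\le R$, and assume that all earlier stages are thin or full. Then $M_j\le4^{i-j}M_i$ for $j\le i$, and in particular $64^{-R}\le M_i^3$. Reset at $i$. For $j<i$, the term $\psi_j$ is unchanged. By (\ref{upper:eq}),
\[
\phi'_{i-1}\le2m^2M_{i-1}^2\,2^{-\ell}M_i\le32\mu M_i^3 .
\]
For $j<i-\ell$, the term $\phi_j$ is unchanged. For $i-\ell\le j\le i-2$, its third argument rises by at most $M_i-M_{i+\ell}$. So these terms together rise by at most
\[
2m^2\sum_{k=1}^{\ell}16^kM_i^2(M_i-M_{i+\ell})\le\nu(M_i^3-M_{i+\ell}^3).
\]
Since $\Phi_d(w')\le\Phi_d(w)+\mu M_i^3$, we conclude that
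\begin{equation}\label{key:eq}
\phi_{i-1}+\sum_{j\ge i}\psi_j\le36\mu M_i^3+\nu(M_i^3-M_{i+\ell}^3)\le\epsilon M_i^3 .
\end{equation}
By Lemma \ref{stage:lem}(ii), stage $i$ is thin or full. By induction, this conclusion and (\ref{key:eq}) hold for all $2\le i\le R$.

Suppose that $2\le i\le R$ and that stages $i,\dots,j-1$ are thin. Lemma \ref{stage:lem}(i) and (\ref{key:eq}) give
\begin{equation}\label{run:eq}
\tfrac1{15}(M_i^3-M_j^3)\le\sum_{k\ge i}\psi_k\le\epsilon M_i^3,\qquad\text{so}\quad M_i-M_j\le15\epsilon M_i\le\tfrac12\,3^{-D}M_i .
\end{equation}
If $\ell$ consecutive stages among the first $R$ were thin, we could take them to be $i,\dots,i+\ell-1$ with stage $i-1$ full. As $\nu\le1/15$, the first inequalities of (\ref{key:eq}) and (\ref{run:eq}) would give $\phi_{i-1}\le36\mu M_i^3$. But $M_{i+\ell}\ge M_i/2$ and $w_{i-1,p},w_{i-1,q}\ge\kappa M_i$, so (\ref{lower:eq}) gives $\phi_{i-1}\ge\theta\kappa^3M_i^3$. This contradicts (\ref{par:eq}), and (i) is proved.

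For (ii), note that $w_{i,u}\le3^{-D}M_i/2$. This holds by definition if stage $i$ is full, and by (\ref{run:eq}) if it is thin. Let $j$ be the first full stage after $i$, so that $j\le i+\ell$ by (i). By (\ref{run:eq}) we have $M_j\ge M_{i+1}/2\ge M_i/8$. Hence $w_{j,u'}\ge3^{-D}M_i/32\ge w_{i,u}/16$.
\end{proof}

\paragraph{Choosing the digits.}
For each $R$ take $w$ as in Lemma \ref{rigid:lem}, and evaluate (\ref{Phi:eq}) at the same $w$ with other digits. Letting $R\to\infty$ yields three facts.
\begin{itemize}
\item[(a)] $V(K,K,\dots)\ge V(0,0,\dots)+\eta\kappa^3$. This is because stage $1$ is full.
\item[(b)] If $d$ and $d'$ agree in their first $j\ell$ places, then $|V(d)-V(d')|\le8^{-j}\eta$. Indeed, at least $j$ of the first $j\ell$ stages are full, so $M_{j\ell+1}\le2^{-j}$.
\item[(c)] If $d_i>0$, then
\[
V(d_1,\dots,d_{i-1},d_i,0,0,\dots)\le V(d_1,\dots,d_{i-1},d_i-1,K,K,\dots).
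\]
Indeed, lowering the $i$th digit loses $\eta w_{i,d_i}^3$. By Lemma \ref{rigid:lem}(ii), raising the later digits gains at least $K/16^3$ times as much, and $K\ge2\cdot3^7-3>16^3$.
\end{itemize}

Let $V(0,0,\dots)<\alpha\le V(K,K,\dots)$. Choose $d_1,d_2,\dots$ in turn, taking for $d_i$ the least digit such that
\[
V(d_1,\dots,d_i,K,K,\dots)\ge\alpha .
\]
Then $V(d_1,\dots,d_i,0,0,\dots)<\alpha$ for every $i$. If $d_i>0$ this follows from (c) and the minimality of $d_i$, and if $d_i=0$ it follows by induction. By (b), both sequences of values converge to $V(d)$. Thus $\alpha=V(d)\in\Pi$, and by (a) these numbers $\alpha$ form an interval of positive length. \qed

\subsection{Other results}

For a $3$-graph $G$ with at least one edge, let
\[
\lambda^*(G)=\sup_x\frac{\lambda(G,x)}{1-\sum_vx_v^3},
\]
the supremum being over weightings that are not concentrated on one vertex. This is the best density obtainable from iterated blow-ups of $G$.

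\begin{corollary}
For every such $G$, no point of $[\lambda^*(G)-\delta,\lambda^*(G))$ is a jump.
\end{corollary}

\begin{proof}
Let $\C$ consist of all $F$ such that $\lambda(F,x)\le\lambda^*(G)(1-\sum_vx_v^3)$ for every weighting $x$. This inequality passes to subgraphs and telescopes under substitution, so $\C$ is closed. Clearly $G\in\C$ and $\lambda(\C)\le\lambda^*(G)$. The reverse inequality is a restatement of $\Lambda(G,\lambda(\C))\le\lambda(\C)$. Now apply Theorem \ref{closed:thm} and (\ref{nonjump:eq}).
\end{proof}

Since $\delta$ is absolute, the behaviour of $K_4^-$ is exceptional.

\begin{corollary}
Only finitely many jumps have the form $\lambda(\C)$ for a closed class $\C$.
\end{corollary}

\begin{proof}
By Theorem \ref{closed:thm} and (\ref{nonjump:eq}), any two of them differ by more than $\delta$.
\end{proof}

\section{Open problems}

We have not settled Erd\H os's question of whether $2/9$ is a jump. Our constructions all contain $C_2$, whose Lagrangian is $0.2315\ldots$, so they say nothing about smaller densities.

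Nor have we determined $\pi(K_4^-)$. If it has the conjectured value $2/7$, then $2/7$ is a jump. Conversely, if $2/7$ is a jump, then Theorem \ref{main:thm} shows that either $\pi(K_4^-)=2/7$ or $\pi(K_4^-)>2/7+\delta$. The two statements would therefore be equivalent if one could take $\delta=0.0014$. The constant produced by our proof is far smaller than this.

Finally, Theorem \ref{main:thm} fixes the left end of the maximal interval of jumps containing $0.2871$, but its right end is unknown. Is $8/27$ a jump?

\end{document}
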